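\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,bm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\proofstep}[1]{\par\medskip\noindent\textit{#1.}\ }
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sg}{\mathsf g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\dd}{\,\mathrm d}
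\newcommand{\ri}{\mathrm i}
\newcommand{\dbl}{d_{\mathrm{BL}}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf\Large Bulk universality of directed Erd\H{o}s--R\'enyi graphs\\ with constant mean degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be the adjacency matrix of the directed Erd\H{o}s--R\'enyi graph with $N$ vertices and edge probability $d/N$. Fix any $d>1$, and let $d_*<1$ solve $d_*e^{-d_*}=de^{-d}$. We prove that in the annulus $d_*<|z|^2<d$ the rescaled eigenvalue process converges to the complex Ginibre process, in measure with respect to the center $z$. We also obtain the law of the distance from a typical eigenvalue to its nearest neighbor. The singular vector input is a sharp estimate on the overlaps between left and right singular vectors of $A-z$, valid on every mesoscopic scale. Planting a few vertices of large degree leaves the law of the graph asymptotically unchanged and borders $A-z$ by complex Gaussian marks. This invariance, together with the overlap estimate, determines the limit.
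\end{abstract}

\tableofcontents

\section{Introduction}
Let $A$ be the adjacency matrix of the directed Erd\H{o}s--R\'enyi graph on $\{1,\ldots,N\}$ with fixed mean degree $d>1$. Thus $A$ has zero diagonal, and its other entries are independent Bernoulli variables of mean $d/N$. We write $x\to y$ when $A_{xy}=1$, and list the eigenvalues with algebraic multiplicity as $\lambda_1,\ldots,\lambda_N\in\C$. Define $d_*\in(0,1)$ and the annulus $\mathbb A_d$ by
\[
 d_*e^{-d_*}=de^{-d},\qquad \mathbb A_d=\{z\in\C:\ d_*<|z|^2<d\}.
\]
The ratio $d_*/d$ is the extinction probability of the Poisson$(d)$ branching process.

The local eigenvalue statistics of a non-Hermitian random matrix are expected to be those of the Ginibre ensemble~\cite{Gi}. For dense matrices with independent entries, Tao and Vu~\cite{TV} proved this when four moments match the Gaussian ones. The matching condition was removed at the edge by Cipolloni, Erd\H{o}s and Schr\"oder~\cite{CES}, and in the bulk by Maltsev and Osman~\cite{MO}, Osman~\cite{O1}, and Dubova and Yang~\cite{DY}. For mean degree at least $N^\varepsilon$, He~\cite{He} proved edge universality for directed Erd\H{o}s--R\'enyi graphs, and Osman~\cite{O2} proved bulk universality for sparse matrices with complex weights. At logarithmic and polylogarithmic degrees, eigenvector delocalization is known~\cite{AT,HK}.

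For fixed $d$ the circular law fails, and even the global distribution is delicate. It was predicted by the cavity method~\cite{RP,MNR}, and Sah, Sahasrabudhe and Sawhney~\cite{SSS} proved that the empirical eigenvalue measure has a deterministic limit. The spectral edge is studied in~\cite{CZ}, and the global law of regular digraphs of fixed degree in~\cite{HH}. None of these works reaches the scale $N^{-1/2}$ of individual bulk eigenvalues.

This paper proves bulk universality in $\mathbb A_d$ for every fixed $d>1$. We first describe the density. For $d_*<r<d$, consider the distributional equation
\begin{equation}\label{rde}
 a\stackrel{\mathrm d}=\frac{\cA}{r+\cA\cB},
\end{equation}
where $\cA$ and $\cB$ are independent, and each is the sum of a Poisson$(d)$ number of independent copies of $a\ge0$. Section~\ref{s:tree} shows that \eqref{rde} has exactly one solution $\nu_r$ with finite nonzero mean. It also shows that the function $F$ below is locally Lipschitz, with derivative locally bounded away from zero:
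\[
 F(r)=\E\frac{r}{r+\cA\cB},\qquad \rho_d(z)=\frac1\pi F'(|z|^2).
\]
Let $\Theta$ be the complex Ginibre process, that is, the determinantal process with kernel $\pi^{-1}\exp(w\bar w'-|w|^2/2-|w'|^2/2)$. Its intensity is $1/\pi$.

\begin{mainthm}[Point-process convergence]
Fix $d>1$. For every nonnegative $f\in C_c(\C)$,
\[
 \lim_{N\to\infty}\int_{\mathbb A_d}\bigg|\E\exp\Big\{-\sum_{j=1}^N
 f\big(\sqrt{\pi\rho_d(z)N}\,(\lambda_j-z)\big)\Big\}
 -\E\exp\Big\{-\int f\dd\Theta\Big\}\bigg|\dd^2z=0 .
\]
\end{mainthm}

Thus the Ginibre limit holds at all deterministic centers outside a set of vanishing area. An exceptional set is necessary, since the spectrum is symmetric about the real axis. We make no claim at a prescribed center, or in the disk $|z|^2\le d_*$. That disk has radius asymptotic to $\sqrt d\,e^{-d/2}$ for large $d$, whereas the outer radius is $\sqrt d$.

Convergence at most centers does not by itself exclude that many eigenvalues accumulate in the exceptional set. The next theorem, proved in Appendix~\ref{s:app}, describes a typical eigenvalue.

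\begin{theorem}[Density and nearest-neighbor distances]\label{t:gap}
Fix $d>1$, $\psi\in C_c(\mathbb A_d)$ and $t>0$. Then $N^{-1}\E\sum_j\psi(\lambda_j)\to\int\psi\rho_d$, and
\[
 \frac1N\E\sum_j\psi(\lambda_j)\,\mathbf 1\Big\{\min_{i\ne j}|\lambda_i-\lambda_j|>\frac t{\sqrt N}\Big\}
 \longrightarrow\int\psi(z)\rho_d(z)\prod_{k\ge1}\bigg(\int_{\pi\rho_d(z)t^2}^\infty\frac{x^ke^{-x}}{k!}\dd x\bigg)\dd^2z .
\]
\end{theorem}

In particular, the limiting law of~\cite{SSS} has density $\rho_d$ on $\mathbb A_d$.

Both theorems rest on an estimate for singular vectors. For $\eta>0$, let $\Pi=\Pi_\eta(z)$ be the orthogonal projection of $\C^{2N}$ onto
\[
 \cL(z)=\{(v,(A-z)v/\eta):v\in\C^N\}.
\]
If $(\sigma_i,u_i,v_i)$ are the singular triples of $A-z$, then $\partial_z\Pi$ has the same nonzero singular values as the overlap matrix with entries $\eta\,u_i^*v_j\,(\sigma_i^2+\eta^2)^{-1/2}(\sigma_j^2+\eta^2)^{-1/2}$. We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Hilbert--Schmidt norms.

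\begin{theorem}[Singular vector overlaps]\label{t:flat}
Suppose that $\eta\to0$ and $N\eta\to\infty$. For every compact $\mathbb K\subset\mathbb A_d$,
\[
 \E\int_{\mathbb K}\Big(\Big|\frac1N\|\partial_z\Pi\|_2^2-\pi\rho_d(z)\Big|+\frac1N\|\partial_z\Pi\|^2\Big)\dd^2z\longrightarrow0 .
\]
\end{theorem}

\subsection{Proof ideas}
The guiding idea comes from the work of He, Huang and Wang~\cite{HHW} on undirected regular graphs of fixed degree. They use a finite-rank modification which preserves the law of the graph and changes the microscopic spectrum by order one. The modification sees the eigenvectors only through finitely many coordinates, called marks. Once the marks are Gaussian, with no loss of variance, invariance determines the local statistics. In~\cite{HHW} the modification is a switching, Gaussianity comes from a refinement of the entropy method of~\cite{BS}, and the limit is identified by the loop equations of~\cite{BH}.

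Our modification adds $K$ vertices of large fixed degree, which we call hubs. The graph already contains order $N$ such vertices, so its law changes by $o(1)$ in total variation. The mark of a hub is a sum of many sampled singular vector coordinates, and is nearly Gaussian provided no variance is lost. We join the hub to the graph by directed paths of several lengths, and a path with $\ell$ interior vertices contributes the factor $z^{-\ell}$. This makes the marks centered and circular, although $A$ is real and nonnegative. Consequently the eigenvalues near $z$ have the same limit as the zeros of
\[
 w\longmapsto\det\begin{pmatrix}A-z-w/\sqrt N&X\\Y^*&0\end{pmatrix},
\]
where $X,Y$ are complex Gaussian $N\times K$ matrices. Theorem~\ref{t:flat} and the rotation invariance of the marks identify these zeros as $K\to\infty$.

For Theorem~\ref{t:flat} we study the finite difference
\begin{equation}\label{Delta}
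 \Delta=\Delta(z,\eta,\varepsilon)=\|\Pi_\eta(ze^{\ri\varepsilon})-\Pi_\eta(z)\|_2^2 .
\end{equation}
A stability property of the cavity equation shows that $\Delta$ hardly depends on $\eta$ when $\varepsilon^2$ is slightly smaller than $\eta$. By the triangle inequality, halving $\varepsilon$ can only increase the angular average of $\sqrt\Delta/\varepsilon$. Alternating these two steps carries a lower bound from the infinite tree down to $\eta\gg1/N$. The integral of $\|\partial_z\Pi\|_2^2$ over the plane is exactly $\pi N$, and a convexity argument then forces equality in the lower bound. Near equality in the triangle inequality gives the operator norm estimate.

Several auxiliary devices are borrowed. The stability lemma combines a Jensen gap, as in~\cite{ASW}, with a mass-transport identity in the spirit of~\cite{Sa}. We also use a martingale corrector~\cite{KV}, a simple form of fluctuation averaging~\cite{EYY}, and the point-picking argument for harmonic maps~\cite{Sc}.

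\paragraph{Organization and notation.}
Section~\ref{s:tree} treats the cavity equation on the tree. Section~\ref{s:graph} proves a local law and Theorem~\ref{t:flat}. Section~\ref{s:marks} constructs the Gaussian marks and proves the main theorem. Throughout, $r=|z|^2$ and $s=\log r$. The constants $c,C>0$, including those in exponents, may vary between occurrences and are uniform for $r$ in a compact subset of $(d_*,d)$. We write $\dbl$ for the bounded-Lipschitz distance and $\av{\cdot}$ for the average over vertices.

\paragraph{Resolvent conventions.}
Put $T=A-z$, $J=\diag(I,-I)$, $\fa=\eta(T^*T+\eta^2)^{-1}$, $\fb=\eta(TT^*+\eta^2)^{-1}$, and
\[
 G=\begin{pmatrix}\eta&T^*\\T&-\eta\end{pmatrix}^{-1}
 =\begin{pmatrix}\fa&\fa T^*/\eta\\T\fa/\eta&-\fb\end{pmatrix}.
\]
Direct calculation gives the Ward identity and a formula for $\Pi$:
\begin{equation}\label{ward}
 \eta G^2=\diag(\fa,\fb),\qquad \Pi=\eta G+\tfrac12(1-J).
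\end{equation}
Let $a_x=\fa_{xx}$ and $b_x=\fb_{xx}$. Then $\av a=\av b$. The quantities $\eta a_x$ increase with $\eta$, the quantities $a_x/\eta$ decrease, and the same holds for $b_x$.

The subspace $\cL(z)$ is holomorphic in $z$, so $\partial_z\Pi$ maps $\cL$ to $\cL^\perp$ and vanishes on $\cL^\perp$. If $\cL(z)$ is the graph of a holomorphic matrix $Q(z)$ over a fixed subspace, then $\partial_z\Pi$ has the same nonzero singular values as
\begin{equation}\label{chart}
 (1+QQ^*)^{-1/2}\,Q'\,(1+Q^*Q)^{-1/2}.
\end{equation}
In particular, $\|\partial_z\Pi\|_2^2=\partial_z\partial_{\bar z}f_\eta$, where $f_\eta=\log\det(T^*T+\eta^2)$.

\section{The cavity equation on the tree}\label{s:tree}

\subsection{General moment and stability tools}
The two lemmas in this subsection concern fixed probability laws. The first is the source of the restriction $r>d_*$.

\begin{lemma}[Moment inequality]\label{l:moment}
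There are $\tau,\kappa_0,\vartheta\in(0,1)$ with the following property. Let $(a_i)$ be a Poisson$(d)$ number of independent samples from a law $\nu$ on $[0,\infty)$. Alternatively, let $\nu$ be the empirical law of at most $N$ numbers, and retain each independently with probability $d/N$. Let $\cB$ be independent of $(a_i)$, with $\PP(\cB<\beta)\le d_*/d+\kappa_0$ for some $\beta>0$. Suppose that
\[
 0\le\hat a\le\min\Big\{\frac1\cB,\ \frac{1+\kappa_0}r\Big(1+\big(\textstyle\sum_i\sqrt{a_i}\big)^2\Big)\Big\}.
\]
If $\varphi(x)$ is $x\min(x,M)^\tau$ or $\min(x,M)^{1+\tau}$, with $1\le M\le\infty$, then
\[
 \E\varphi(\hat a)\le\vartheta\int\varphi\dd\nu+C_\beta\Big(1+\int x^{(1+\tau)/2}\dd\nu\Big)^2 .
\]
\end{lemma}

\begin{proof}
The event $\cB\ge\beta$ contributes at most $\beta^{-1-\tau}$. Both functions are nondecreasing, are bounded by $x^{1+\tau}$, and satisfy $\varphi(tx)\le t^{1+\tau}\varphi(x)$ for $t\ge1$. Hence $\varphi(x+y)\le(1+\kappa_0)^{1+\tau}\varphi(x)+C\varphi(y)$. If there are $n$ samples and the two largest are $a_{(1)}\ge a_{(2)}$, then $(\sum\sqrt{a_i})^2\le(1+\kappa_0)a_{(1)}+Cn^2a_{(2)}$. Moreover,
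\[
 \E\varphi(a_{(1)})\le d\int\varphi\dd\nu,\qquad
 \E\, n^4a_{(2)}^{1+\tau}\le\E\, n^4\sum_{i\ne j}(a_ia_j)^{(1+\tau)/2}\le C\Big(\int x^{(1+\tau)/2}\dd\nu\Big)^2 .
\]
The claim follows with $\vartheta=(d_*+d\kappa_0)\big((1+\kappa_0)^3\max(1,1/r)\big)^{1+\tau}$. This is less than one for small $\kappa_0$ and $\tau$.
\end{proof}

Now let $\mathfrak p,\mathfrak q$ be laws of nonnegative triples $\bm a=(a,a',\alpha)$ and $\bm b=(b,b',\beta)$. Take independent Poisson$(d)$ families of samples $\bm a_i$ and $\bm b_j$, with sums $(\cA,\cA',\sA)$ and $(\cB,\cB',\sB)$. With $Z=r+\cA\cB$ and $Z'=r+\cA'\cB'$, let $\hat{\mathfrak p},\hat{\mathfrak q}$ be the laws of
\begin{equation}\label{hat}
 \hat{\bm a}=\Big(\frac\cA Z,\ \frac{\cA'}{Z'},\ \frac{r\sA+\cA\cA'\sB}{ZZ'}\Big),\qquad
 \hat{\bm b}=\Big(\frac\cB Z,\ \frac{\cB'}{Z'},\ \frac{r\sB+\cB\cB'\sA}{ZZ'}\Big).
\end{equation}
Two special cases matter. The relation $(\alpha,\beta)=(a,b')$ is preserved by \eqref{hat}, and serves to compare two solutions of the cavity equation. When $a'=a$ and $b'=b$, the third coordinate obeys the \emph{linear recursion}
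\begin{equation}\label{linear}
 \hat\alpha=(r\sA+\cA^2\sB)/Z^2,\qquad\hat\beta=(r\sB+\cB^2\sA)/Z^2 .
\end{equation}

\begin{lemma}[Stability]\label{l:stab}
Fix $c_0,C_0>0$ and let $0\le e\le1$. Suppose that $\dbl(\hat{\mathfrak p},\mathfrak p)+\dbl(\hat{\mathfrak q},\mathfrak q)\le e$, that $\alpha\le C_0(a+a')$ and $\beta\le C_0(b+b')$, and that each $x\in\{a,a',b,b'\}$ satisfies
\begin{equation}\label{regular}
 \PP(x\ge c_0)\ge c_0,\qquad \E(x-t)_+\le C_0(1+t)^{-c_0}+e\quad(t\ge0).
\end{equation}
Then there is $\xi\in[0,C]$ such that $\E|\alpha-\xi a'|+\E|\beta-\xi b|\le Ce^c$.
\end{lemma}

\begin{proof}
We may assume that $e$ is small.

\proofstep{1. A sum of Jensen gaps}
Suppose first that all samples are positive. Put $\xi_i=\alpha_i/a_i'$ and $\xi_j=\beta_j/b_j$, and define symmetric weights between distinct samples by
\[
 c_{ij}=\frac{ra_i'b_j}{ZZ'},\qquad c_{jj'}=\frac{\cA\cA'b_jb_{j'}}{ZZ'},\qquad c_{ii'}=\frac{\cB\cB'a_i'a'_{i'}}{ZZ'}.
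\]
Let $x,y$ run over the samples of both kinds, and put $v_x=\sum_{y}c_{xy}$. By symmetry of the weights,
\begin{equation}\label{gap}
 \mathcal D:=\sum_x\Big[\Big(v_x\sum_yc_{xy}\xi_y\Big)^{1/2}-\sum_yc_{xy}\sqrt{\xi_y}\Big]
 =\sum_x\Big[\Big(v_x\sum_yc_{xy}\xi_y\Big)^{1/2}-v_x\sqrt{\xi_x}\Big].
\end{equation}
Each term of the first sum is nonnegative. Let $(\hat a,\hat a',\hat\alpha)$ be computed without the sample $j$. Substitution gives
\[
 v_j=\frac{b_j\hat a'}{(1+\hat ab_j)(1+\hat a'b_j')},\qquad
 \sum_yc_{jy}\xi_y=\frac{b_j\hat\alpha}{(1+\hat ab_j)(1+\hat a'b_j')}.
\]
Hence the term $j$ of the second sum equals $\mathcal U(\hat{\bm a},\bm b_j)$, where
\[
 \mathcal U(\bm a,\bm b)=\frac{b\sqrt{a'\alpha}-a'\sqrt{b\beta}}{(1+ab)(1+a'b')}.
\]
In the same way, the term $i$ equals $-\mathcal U(\bm a_i,\hat{\bm b})$, with $\hat{\bm b}$ computed without $i$. All these terms extend continuously to nonnegative samples. The Mecke formula for Poisson processes gives
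\[
 \E\mathcal D=d\int\mathcal U\dd(\hat{\mathfrak p}\otimes\mathfrak q-\mathfrak p\otimes\hat{\mathfrak q}).
\]
We have $|\hat{\bm a}|\le C(\cA+\cA')$ and $|\hat{\bm b}|\le C(\cB+\cB')$, so these vectors satisfy the tail bound in \eqref{regular} with other constants. The function $\mathcal U$ is bounded by $C|\bm a||\bm b|$, and is $\frac12$-H\"older with constant $CM^C$ on $\{|\bm a|,|\bm b|\le M\}$. Truncating at a small negative power of $e$ therefore gives $\E\mathcal D\le Ce^c$.

\proofstep{2. Two independent branches}
On the event that there are two samples $\bm a_1,\bm a_2$ and one sample $\bm b$, the term of $\bm b$ in the first sum of \eqref{gap} is
\[
 \frac{rb}{ZZ'}\Big[\sqrt{\cA'\sA}-\sqrt{a_1'\alpha_1}-\sqrt{a_2'\alpha_2}\Big]
 \ge\frac{rb}{ZZ'}\,\frac{\big(\sqrt{a_2'\alpha_1}-\sqrt{a_1'\alpha_2}\big)^2}{2\sqrt{\cA'\sA}}.
\]
With probability at least $c$ we have $a_2',b\ge c_0$ and $|\bm a_2|,|\bm b|\le C$. Fix $M\ge1$. By Fubini's theorem, some value $\xi=\alpha_2/a_2'\le C$ satisfies
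\[
 \E\big[(\sqrt\alpha-\sqrt{\xi a'})^2;\ |\bm a|\le M\big]\le CM^Ce^c .
\]
Together with the tail bound, this gives $\E|\alpha-\xi a'|\le Ce^c$. Symmetrically, $\E|\beta-\tilde\xi b|\le Ce^c$ for some $\tilde\xi\le C$.

\proofstep{3. The two constants agree}
Step~2 also applies to $(\alpha,\beta)=(a,b')$. It follows that $\min(a,a')\ge c$ with probability at least $c$. Since $\hat{\mathfrak p}$ is close to $\mathfrak p$, we have $\E|\hat\alpha-\xi\hat a'|\le Ce^c$. When there is exactly one sample of each kind,
\[
 ZZ'(\hat\alpha-\xi\hat a')=r(\alpha-\xi a')+aa'(\beta-\xi b).
\]
Thus $|\xi-\tilde\xi|\le Ce^c$.
\end{proof}

\subsection{The fixed point}
The local weak limit of the graph is the unimodular directed tree in which each vertex has independent Poisson$(d)$ numbers of out-children and in-children~\cite{AL}. On this tree the operator $\big(\begin{smallmatrix}0&T^*\\T&0\end{smallmatrix}\big)$ is almost surely essentially self-adjoint, so $G$ is defined. For fixed $\eta>0$, the empirical laws of diagonal entries of products of resolvents converge in probability to their laws at the root; see~\cite{BL,Bo}.

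Let $a$ be the root entry of $\fa$ on the tree. The Schur complement formula gives
\begin{equation}\label{treerec}
 a=\frac{\cA}{r+\cA\cB},\qquad\cA=\eta+\sum_ia_i,\qquad\cB=\eta+\sum_jb_j .
\end{equation}
Here $a_i$ and $b_j$ are computed in the subtrees of the out-children and in-children. Reversing all edges shows that they all have the law of $a$. Put $q=r/(r+\cA\cB)$ and
\[
 \Phi_\eta(s)=\lim_{N\to\infty}N^{-1}\E f_\eta(z),\qquad \Phi=\lim_{\eta\downarrow0}\Phi_\eta .
\]
These functions are convex, and $\Phi_\eta'=\E q$ because the root entry of $G_{12}$ is $-\bar z/(r+\cA\cB)$. Jensen's formula and the arithmetic--geometric mean inequality give $s\le\Phi_\eta(s)\le\log(r+d+\eta^2)$.

\begin{proposition}[The limit $\eta\downarrow0$]\label{p:fixed}
Let $d_*<r<d$.

\noindent\textup{(i)} Equation \eqref{rde} has a unique solution $\nu_r$ with finite nonzero mean. It is continuous in $r$, and $\nu_r(\{0\})=d_*/d$. As $\eta\downarrow0$, the law of $a$ converges to $\nu_r$, locally uniformly in $r$, and $\E a^{1+\tau}$ stays bounded.

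\noindent\textup{(ii)} Suppose that the laws of $a$ and $b$ are fixed by the first coordinates of \eqref{hat}, satisfy \eqref{regular} with $e=0$, and have equal means. Then both are $\nu_r$.

\noindent\textup{(iii)} We have $\Phi'(s)=F(r)$. Moreover, $\Phi(s)=s$ for $s\ge\log d$, and $\Phi'$ has no jump at $\log d$.
\end{proposition}

\begin{proof}
Let $\eta\to0$ and let $r$ converge. Take a subsequential limit of the law of $a$ on $[0,\infty]$. It solves $1/a=r/\cA+\cB$ in distribution. The numbers $m_\infty=d\,\PP(a=\infty)$ and $m_+=d\,\PP(a>0)$ of the limit satisfy
\[
 m_\infty=d(1-e^{-m_\infty})e^{-m_+},\qquad m_+=d(1-e^{-m_+})e^{-m_\infty}.
\]
If $m_\infty>0$, then the decreasing function $x/(e^x-1)$ takes the same value at $m_\infty$ and $m_+$, so $m_\infty=m_+$. If $m_\infty=0$, then $m_+\in\{0,d-d_*\}$. We exclude the two degenerate cases.

\proofstep{1. The limit is not zero}
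Let $\varphi(x)=\min(x,1)$. Equation \eqref{treerec} gives $\varphi(a)\ge\varphi(\cA)/(\max(r,1)+\cB)$. Also $\varphi(\cA)\ge1-\prod_i(1-\varphi(a_i))$, and the right side has mean $1-e^{-d\E\varphi(a)}$. If $a\to0$ in probability, we obtain $\E\varphi(a)\ge(d/\max(r,1)-o(1))\E\varphi(a)$. This is impossible because $a>0$.

\proofstep{2. The limit has no mass at infinity}
Suppose that $m_\infty=m_+=m>0$. Put $p=e^{-m}$ and $\theta=dp=m/(1-e^{-m})>1$. Call a value \emph{small} if $a\le1$ and \emph{large} otherwise. The variable $y=\min(a,1/a)$ tends to zero in probability. Fix a small $\kappa>0$, and choose $t_\eta\to0$ with $\PP(y>t_\eta)\le\kappa\le\PP(y\ge t_\eta)$. Along a further subsequence, the limits
\[
 g_-(t)=\lim\PP(a\le1,\ y>tt_\eta),\qquad g_+(t)=\lim\PP(a>1,\ y>tt_\eta)
\]
exist at their points of continuity.

Consider a distinguished child with $y=y_0>t_\eta$, all other children having $y\le t_\eta$. Such events are disjoint for different children. Up to factors $1+o(1)$, equation \eqref{treerec} has the following consequences.
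\begin{itemize}
\item Suppose that the distinguished child is an out-child and all other children are small. Then the root has the same type as that child, with $y\ge y_0/r$ in the small case and $y\ge ry_0$ in the large case.
\item Suppose that it is an in-child, the other in-children are small, and some out-child is large. Then the root has the opposite type, with $y\ge y_0$.
\end{itemize}
The conditions on the other children have limiting probabilities $p^2-O(\kappa)$ and $p(1-p)-O(\kappa)$. So there is $\theta'>1$ such that, for almost every large $t$,
\[
 g_-(t)\ge\theta'\big[p\,g_-(rt)+(1-p)g_+(t)\big],\qquad
 g_+(rt)\ge\theta'\big[p\,g_+(t)+(1-p)g_-(rt)\big].
\]
The second configuration also shows that $\PP(t_\eta/2\le a\le1)\ge c\kappa$. A root with many such out-children and no in-children shows that $g_-(t)>0$ for every $t$. The displayed inequalities then bound $g_-/g_+$ above and below for large $t$. Multiplying them and using the arithmetic--geometric mean inequality gives
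\[
 (g_-/g_+)(t)\ge\theta'^2\,(g_-/g_+)(rt).
\]
Iteration from a sufficiently large $t$ gives a contradiction.

\proofstep{3. Moments and uniqueness}
Every limit is therefore finite, with $\PP(\cB=0)=\PP(a=0)=d_*/d$. For small $\eta$, Lemma~\ref{l:moment} applies with a fixed $\beta$ and $M=\infty$. Since
\[
 (\E a^{(1+\tau)/2})^2\le2t^{1+\tau}+2\PP(a>t)\,\E a^{1+\tau}
\]
and $a\le1/\eta$, tightness gives $\E a^{1+\tau}\le C$. The second choice of $\varphi$ in that lemma, with $M\to\infty$, shows that every solution with finite nonzero mean has a finite moment of order $1+\tau$.

Given two pairs of laws as in (ii), the Schauder--Tychonoff theorem provides couplings $(a,a')$ and $(b,b')$ fixed by the first two coordinates of \eqref{hat}. Lemma~\ref{l:stab} with $e=0$ gives $a=\xi a'$ and $b'=\xi b$. Equality of the means forces $\xi=1$. This proves (i) and (ii).

\proofstep{4. The outer edge}
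Part (i) gives $\Phi'=F$. For $r>d$ we have $\E a\le(\eta+d\E a)/r$, so $a\to0$ and $\Phi'=1$. The bounds on $\Phi_\eta$ then give $\Phi(s)=s$. For $r<d$, taking means in \eqref{rde} yields $\E[\cA q]=(r/d)\E\cA$. As $q$ decreases with $\cA$, it follows that $F(r)\ge r/d$. Hence $F(r)\to1$ as $r\uparrow d$.
\end{proof}

\subsection{Radial derivatives and angular differences}
Let $\chi=\partial_s\log a$ on the tree. The Ward identity gives $|\chi|\le C/\eta$. Differentiating \eqref{treerec} gives
\begin{equation}\label{chi}
 \chi=\sum_ip_i\chi_i-\sum_jp_j\chi_j-q,\qquad p_i=\frac{qa_i}{\cA},\qquad p_j=\frac{(1-q)b_j}{\cB}.
\end{equation}
The weights $p_i,p_j$ have sum at most one.

\begin{lemma}[Moments of the radial derivative]\label{l:chi}
For every $k$, the moment $\E|\chi|^k$ stays bounded as $\eta\downarrow0$.
\end{lemma}

\begin{proof}
\proofstep{1. A reverse H\"older inequality}
Choose $\gamma>0$ and $M$ such that $d_*\max(1,1/r)^\gamma+d/M<1$. Put $\omega(t)=\min(\max(t,1)^\gamma,M)$. Add to the root an out-child or an in-child with value $t$. In each case let $a$ be the new root value and $p$ the weight of that child in \eqref{chi}. We claim that, for large $k$ and small $\eta$,
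\begin{equation}\label{lyap}
 d\,\E_{\rm out}[\omega(a)p^k]+d\,\E_{\rm in}[\omega(a)p^k]\le(1-c)\,\omega(t)\qquad(t>0).
\end{equation}
Below, $\cA$ and $\cB$ omit the added child, and $o(1)$ refers to $\eta\to0$ followed by $k\to\infty$.

For an out-child, $a\le t/(rp)$. Also $p\le1/(1+\cA)$ if $t\le1$, and $p\le r/(r+\cB)$ if $t\ge1$. The first term is therefore at most $\omega(t)\max(1,1/r)^\gamma(d_*+o(1))$. For an in-child with $t\ge M^{1/\gamma}$ we have $a\le1$, so the second term is at most $d=\omega(t)d/M$. For smaller $t$ we have $p\le M^{1/\gamma}\cA/(r+M^{1/\gamma}\cA)$, and the second term is $o(1)$. This proves \eqref{lyap}.

Take absolute values in \eqref{chi}, raise to a large integer power $k$, and multiply by $\omega(a)$. By \eqref{lyap}, the pure $k$th powers contribute at most $(1-c)\E[\omega(a)|\chi|^k]$. By independence of the children, the other terms contribute at most $C_k(1+\|\chi\|_{L^{k-1}})^k$. Interpolation gives $\|\chi\|_{L^k}\le C_k(1+\|\chi\|_{L^1})$.

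\proofstep{2. The first moment}
Suppose that $\|\chi\|_{L^1}\to\infty$ along a sequence with $\eta\to0$. Then $\tilde\chi=\chi/\|\chi\|_{L^1}$ is bounded in every $L^k$. For large $L$, let
\[
 \alpha=a(1+\tilde\chi/L),\qquad\beta=a(1-\tilde\chi/L),
\]
both clipped to $[0,2a]$. By \eqref{chi}, the laws of $(a,a,\alpha)$ and $(a,a,\beta)$ satisfy Lemma~\ref{l:stab} with $e=C_kL^{-k}+o(1)$. Hence $\limsup\E|\alpha-\beta|\le C_kL^{-ck}$. Multiply by $L$, take $ck>1$, and let $L\to\infty$. We obtain $a\tilde\chi\to0$ in probability.

When only finitely many vertices can be reached from the root by directed paths, $a\to0$ by $a\le\cA/r$. This event has probability $d_*/d=\nu_r(\{0\})$. So $1/a$ is tight on its complement, and $\tilde\chi\to0$ there. On the event itself $1-q\to0$, and \eqref{chi} gives $\tilde\chi\to0$ by induction on the length of the longest directed path from the root. This contradicts $\E|\tilde\chi|=1$.
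\end{proof}

\begin{proposition}[Angular differences at fixed $\eta$]\label{p:energy}
For small $\eta$ we have $c\le\Phi_\eta''\le C$. For fixed $\eta$ and $\varepsilon$, the ratio $\Delta/(2N\varepsilon^2)$ converges in probability to a constant. For each $\gamma>0$, this constant is $\Phi_\eta''(s)+o(1)$ as $\eta\downarrow0$, uniformly for $\varepsilon^2\le\eta^{1+\gamma}$.
\end{proposition}

In particular, $F$ has the properties stated in the introduction.

\begin{proof}
Differentiating $\E q$ and using Lemma~\ref{l:chi} gives $\Phi_\eta''\le C$.

\proofstep{1. A measure on paths}
The operator $G$ acts on a tree with two vertices $(x,1),(x,2)$ for each $x$. An edge of squared weight $t=1$ joins $(x,2)$ to $(y,1)$ when $x\to y$. A \emph{vertical} edge of squared weight $t=r$ joins $(x,1)$ to $(x,2)$. Let $\sg_{v|v_-}$ be the modulus of the diagonal resolvent entry at $v$ after deletion of its neighbor $v_-$. Then
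\begin{equation}\label{cavity}
 1/\sg_{v|v_-}=\eta+\sum_{v'\sim v,\ v'\ne v_-}t_{vv'}\,\sg_{v'|v}.
\end{equation}
This defines a nonbacktracking walk. Having reached $v$ from $v_-$, it stops with probability $\eta\sg_{v|v_-}$ and moves to $v'$ with probability $t_{vv'}\sg_{v|v_-}\sg_{v'|v}$. At the initial vertex $v_0$ no neighbor is deleted, and we give the walk total mass $\eta|G_{v_0v_0}|\le1$.

Resolvent entries on a tree factorize along paths, so the path from $v_0$ to $v$ has mass $\eta^2|G_{v_0v}|^2$. By the Ward identity on subtrees, the walk stops almost surely, and the total mass of all paths through a directed edge $(v,v')$ is
\begin{equation}\label{passage}
 x/(1+x)^2\le1,\qquad x=t_{vv'}\sg_{v|v'}\sg_{v'|v}.
\end{equation}
Let $\mu$ be the expected measure of the paths starting at the two copies of the root. Put $\varsigma=1$ on the vertices $(x,1)$ and $\varsigma=-1$ on the others. The height $h$ of a path is the sum of $\varsigma_{v'}$ over its vertical steps $(v,v')$.

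Replacing $z$ by $ze^{\ri\varepsilon}$ multiplies $G_{v_0v}$ by the phase $e^{\ri\varepsilon h}$. Hence $\Delta/N\to\int|e^{\ri\varepsilon h}-1|^2\dd\mu$. The second angular derivative of $\Pi$ has norm at most $C\eta^{-2}$. Taking first and second differences and letting $\varepsilon\to0$ therefore gives
\begin{equation}\label{hmom}
 \int h^2\dd\mu=2\Phi_\eta'',\qquad\int h^4\dd\mu\le C\eta^{-4}.
\end{equation}

\proofstep{2. The height is diffusive}
Differentiating \eqref{cavity} shows that $h+\varsigma_v\partial_s\log\sg_{v|v_-}$ is a martingale along the walk, if the second term is set to zero after stopping. Put $L=\eta^{-\gamma/8}$. Call $v$ bad if its degree, or $|\partial_s\log\sg_{v'|v}|$ for some neighbor $v'$, exceeds $L$. By mass transport, \eqref{passage} and Lemma~\ref{l:chi}, the paths which visit a bad vertex have $\mu$-measure $O(\eta^{10})$.

At any other vertex the martingale increment is $O(L)$. At such a vertex either $\sg_{v|v_-}\ge c/L$, or the steps to neighbors with $\sg_{v'|v}\le1$ have total probability at most $1/2$. In both cases the walk stops within two steps with probability at least $c\eta/L$. Outside measure $O(\eta^{10})$ it therefore makes at most $L^2/\eta$ steps, and Azuma's inequality gives $|h|\le L^3\eta^{-1/2}$. On these paths $\varepsilon h=o(1)$. By \eqref{hmom} the other paths contribute $o(1)$ to $\int h^2\dd\mu$. This proves the last assertion.

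\proofstep{3. The lower bound}
Martingale increments are orthogonal. Consider the two steps $(x,1)\to(x,2)\to(y,1)$ following an arrival along a nonvertical edge. With $b$ an independent copy of $a$, formula \eqref{passage} gives
\[
 \Phi_\eta''\ge c\,\E\Big[\frac{ab}{(1+ab)^2}\sum_ip_i(\chi_i-1-\chi)^2\Big].
\]
Suppose that this tends to zero along a sequence with $\eta\to0$. Condition on the existence of an infinite directed path from the root, and choose uniformly an out-child $i$ with the same property. Then $\chi_i-\chi\to1$ in probability. But $\chi_i$ and $\chi$ have the same conditional law, and these laws are tight. This is a contradiction.
\end{proof}

\section{Singular vectors of the finite graph}\label{s:graph}

In this section $\eta\le1$ and $\delta=\eta+(N\eta)^{-1}$. A prime denotes evaluation at $z'=ze^{\ri\varepsilon}$.

\subsection{Removing a vertex}
Fix a vertex $o$. The superscript $\circ$ refers to the graph without $o$, and $\E_o$ averages the edges at $o$. Let $\bm x,\bm y$ be the indicator vectors of its in-neighbors and out-neighbors. Let $H$ be the matrix with the two columns $(0,\bm x)$ and $(\bm y,0)$, and put
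\[
 \cA=\eta+\bm y^*\fa^\circ\bm y,\qquad\cB=\eta+\bm x^*\fb^\circ\bm x,\qquad\zeta=\bm y^*G^\circ_{12}\bm x .
\]
Let $e_o$ be the matrix of the two coordinate vectors at $o$. The Schur complement formula gives
\begin{gather}
 g:=e_o^*Ge_o=\frac1{|z+\zeta|^2+\cA\cB}\begin{pmatrix}\cA&-\bar z-\bar\zeta\\-z-\zeta&-\cB\end{pmatrix},\label{schur}\\
 \eta G=\eta G^\circ+UgU^*,\qquad\sqrt\eta\,Ge_o=Ug,\qquad U=\sqrt\eta\,(e_o-G^\circ H).\label{update}
\end{gather}
Here $G^\circ$ is padded with zeros, and $U^*U=\diag(\cB,\cA)$.

Let $f$ be a vector and $W$ a matrix, both independent of the edges at $o$. Then $\E_o|\bm y^*f|^2\le C|f|^2/N$, and Cauchy--Schwarz gives
\begin{equation}\label{offdiag}
 \E_o\Big\|H^*WH-\diag\Big(\sum_{x\to o}(W_{22})_{xx},\sum_{o\to y}(W_{11})_{yy}\Big)\Big\|\le\frac{C\|W\|_2}N .
\end{equation}
Fix $\kappa_1>0$ such that $|\zeta|\le\kappa_1$ implies $|z+\zeta|^2\ge r/(1+\kappa_0)$. Since $a_o\le1/\cB$ and $|G_{12}^\circ\bm x|^2\le\cB/\eta$, Chebyshev's inequality yields
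\begin{equation}\label{zeta}
 \E\big[a_o\mathbf 1_{|\zeta|>\kappa_1}\,\big|\,A^\circ,\bm x\big]\le C/(N\eta).
\end{equation}

A \emph{chain} is a matrix $W=\eta^{-1}P(\Pi,\Pi',J)$, where $P$ is a fixed noncommutative polynomial. For example, $G$ is a chain. By \eqref{update}, $W-W^\circ$ has bounded rank and norm $O(1/\eta)$. Thus
\begin{equation}\label{rank}
 \frac1N\sum_v|W_{vv}-W^\circ_{vv}|\le\frac C{N\eta}.
\end{equation}

\begin{lemma}[Fluctuation averaging]\label{l:fluct}
Let $\bm k_x$ list the diagonal entries at $x$, in both blocks, of finitely many chains. Let $\nu$ be its empirical law, and let $\bar\nu$ be the average over $o$ of the law of $\bm k_o$ under $\E_o$. If $\varphi$ is $1$-Lipschitz and bounded by one, then $\E|\int\varphi\dd(\nu-\bar\nu)|^2\le C/(N\eta)$. Moreover, outside an event of probability $C(N\eta)^{-c}$, the bound $\av{|\bm k|}\le C$ implies $\dbl(\nu,\bar\nu)\le C(N\eta)^{-c}$.
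\end{lemma}

\begin{proof}
Put $D_x=(1-\E_x)\varphi(\bm k_x)$. For $x\ne o$ we have $\E[D_oD_x^\circ]=0$, while \eqref{rank} and exchangeability give $\E|D_x-D_x^\circ|\le C/(N\eta)$. This proves the first assertion. For the second, apply the first to a Lipschitz partition of unity of mesh $(N\eta)^{-c}$ on a box of side $(N\eta)^c$, with $c$ small.
\end{proof}

\subsection{A local law}
Let $\nu^a,\nu^b$ be the empirical laws of $(a_x)$ and $(b_x)$. Define the event
\[
 \cG_\kappa=\Big\{\dbl(\nu^a,\nu_r)+\dbl(\nu^b,\nu_r)+\Big|\av a-\int x\dd\nu_r\Big|\le\kappa\Big\}.
\]

\begin{proposition}[Local law]\label{p:local}
For every small $\kappa>0$ there are $\delta_0>0$ and $C$ with the following property. If $\delta\le\delta_0$, then with probability at least $1-C(N\eta)^{-c}$ the event $\cG_\kappa$ holds and
\begin{equation}\label{tails}
 \av{(a-t)_++(b-t)_+}\le C(1+t)^{-\tau}+C(N\eta)^{-c}\qquad(t\ge0).
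\end{equation}
\end{proposition}

\begin{proof}
Transposition of $A$ exchanges $a$ and $b$, so we estimate only $a$.

\proofstep{1. The far tail}
On $\cG^\circ_{2\kappa}$ we have $\|G^\circ\|_2^2\le CN/\eta$. For small $\kappa$, $\beta$ and $\delta_0$, estimate \eqref{offdiag} shows that $\cB<\beta$ has conditional probability at most $d_*/d+\kappa_0$. Apply Lemma~\ref{l:moment} to $a_o\mathbf1_{|\zeta|\le\kappa_1}$. For both choices of $\varphi$, on $\cG^\circ_{2\kappa}$,
\begin{equation}\label{onestep}
 \E_o\varphi(a_o)\le\vartheta\av{\varphi(a^\circ)}+C+\E_o[\varphi(a_o);|\zeta|>\kappa_1].
\end{equation}
Take $\varphi(x)=x\min(x,M)^\tau\ge M^\tau(x-M)_+$. Use exchangeability and \eqref{onestep} to remove $\lfloor\sqrt{N\eta}\rfloor$ vertices, one at a time. By \eqref{rank}, each removal increases the tolerance in $\cG_\kappa$ by at most $C/(N\eta)$, so it stays below $2\kappa$. At the last step bound $\av\varphi$ by $CM^\tau$. The result is
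\begin{equation}\label{far}
 \E[\av{(a-M)_+};\cG_\kappa]\le C\big(M^{-\tau}+\vartheta^{\sqrt{N\eta}}+\mathfrak e_M\big),
\end{equation}
where
\[
 \mathfrak e_M=\max\E\big[a_o\min(1,a_o/M)^\tau;\ |\zeta|>\kappa_1,\ \cG^\circ_{2\kappa}\big]\le C/(N\eta).
\]
The maximum is over the graph sizes encountered, and the bound follows from \eqref{zeta}.

\proofstep{2. The remaining tail}
Let $M$ be a small positive power of $N\eta$. By \eqref{far}, we have $\av{(a-M)_+}\le(N\eta)^{-c}$ on $\cG_\kappa$, outside probability $C(N\eta)^{-c}$. Now take $\varphi(x)=\min(x,M)^{1+\tau}$ and average \eqref{onestep} over $o$. Lemma~\ref{l:fluct}, \eqref{zeta} and \eqref{rank} give $\av{\varphi(a)}\le\vartheta\av{\varphi(a)}+C$, with the same exceptional probability. These two bounds imply \eqref{tails} on $\cG_\kappa$.

\proofstep{3. Continuity in $\eta$}
On $\cG_\kappa$, and outside probability $C(N\eta)^{-c}$, formulas \eqref{schur}, \eqref{offdiag}, \eqref{rank} and Lemma~\ref{l:fluct} show that $(\nu^a,\nu^b)$ is fixed by the first coordinates of \eqref{hat}, up to $C\delta^c$ in $\dbl$. Consider a limit of such pairs as $\delta\to0$. By \eqref{tails} the means converge, so the limit satisfies Proposition~\ref{p:fixed}(ii) and equals $(\nu_r,\nu_r)$. Thus, for small $\delta_0$ and $\delta\le2\delta_0$,
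\[
 \PP(\cG_\kappa\setminus\cG_{\kappa/4})\le C(N\eta)^{-c}.
\]
By monotonicity in $\eta$, there is $\gamma=\gamma(\kappa)>0$ such that $\cG_{\kappa/4}$ at $\eta$ implies $\cG_\kappa$ throughout $[\eta/(1+\gamma),\eta]$. At the fixed value $\eta=\delta_0$, the event $\cG_{\kappa/4}$ has probability $1-O(1/N)$. This follows from local weak convergence, Proposition~\ref{p:fixed}(i), and the bounded differences inequality applied to the rows of $A$. Decrease $\eta$ geometrically and sum the exceptional probabilities.
\end{proof}

The additive error in \eqref{tails} still permits a few localized singular vectors. The next lemma excludes them, and prevents loss of variance in the marks.

\begin{lemma}[Uniform integrability at the microscopic scale]\label{l:ui}
Let $z\in\mathbb A_d$ be transcendental, and let $\eta=n/N$ with $n$ fixed. For every $\gamma>0$,
\[
 \lim_{M\to\infty}\limsup_{N\to\infty}\PP\big(\av{(a-M)_++(b-M)_+}>\gamma\big)=0 .
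\]
\end{lemma}

\begin{proof}
The quantity $\eta a_x$ increases with $\eta$, and $\PP(\cG_\kappa)\to1$ as $n\to\infty$. In view of \eqref{far}, it suffices to show that $n\limsup_M\limsup_N\mathfrak e_M$ is arbitrarily small when $\kappa$ is small and $n$ is large. The event $\cB\ge\beta$ contributes zero to this limit, since $a_o\le1/\beta$ there.

Let $S$ be the set of vertices of the graph without $o$ from which an in-neighbor of $o$ can be reached, including these in-neighbors. Let $\mathcal S$ be the event that $|S|\le L$ and $S$ contains no directed cycle. On $\mathcal S$, the vector
\[
 f=-\sum_{k\ge0}z^{-k-1}(A^\circ)^k\bm x
\]
is supported on $S$, has norm at most $C_L$, and solves $T^\circ f=\bm x$. Therefore
\[
 \cB\le C_L\eta,\qquad\zeta=\bm y^*f-\eta\,\bm y^*\fa^\circ f .
\]
The limiting probability of $\mathcal S$ tends to $d_*/d$ as $L\to\infty$. On the other hand, $\PP(\cB<\beta,\cG^\circ_{2\kappa})$ exceeds $d_*/d$ by an arbitrarily small amount when $\beta,\kappa$ are small and $n$ is large. So $\PP(\cB<\beta,\mathcal S^c,\cG^\circ_{2\kappa})$ is arbitrarily small. By \eqref{zeta}, the same is true of its contribution to $n\mathfrak e_M$.

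It remains to treat $\mathcal S$. If $o$ has no out-neighbor in $S$, then $\bm y^*f=0$. Chebyshev's inequality and $a_o\le1/\eta$ bound the conditional contribution of this case by $Cf^*\fa^\circ f/N$. The opposite case has conditional probability at most $dL/N$. Since $z$ is transcendental and $\bm y^*f$ is one of finitely many integer polynomials in $1/z$, we have $|z+\bm y^*f|\ge c_{L,z}$. Also $\eta|\bm y^*\fa^\circ f|\le C_L\sqrt{\eta\cA}$. Thus $|z+\zeta|^2+\eta\cA\ge c_{L,z}$, and $a_o\le C_{L,z}\cA$. Together the two cases contribute at most
\[
 \frac{C_{L,z}}N\,\E\Big[1+\sum_{x\in S}a_x^\circ;\ \mathcal S,\ \cG^\circ_{2\kappa}\Big]
 \le\frac{C_{L,z}}N\,\E\big[1+\av{a^\circ_x\,|B_L(x)|};\ \cG^\circ_{2\kappa}\big],
\]
where $B_L(x)$ is the ball of radius $L$ about $x$ in the graph without $o$. Ball sizes have bounded second moments and $a_x^\circ\le N/n$. Splitting at $|B_L(x)|=\sqrt N$ shows that the right side is $O(N^{-1/2})$.
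\end{proof}

\subsection{Two spectral parameters}

\begin{proposition}[Slow variation in $\eta$]\label{p:slow}
Let $\delta\le\delta_0$ and $\varepsilon^2\le\eta$, and put $u=\Delta/(N\eta)$. Always $|\eta\partial_\eta\Delta|\le2\Delta$. With probability at least $1-C\delta^c$,
\[
 |\eta\partial_\eta\Delta|\le CN\eta\,(u+\delta^c)^{1+c}.
\]
\end{proposition}

\begin{proof}
Put $E=G-G'$ and $\Gamma=\Pi+\Pi'-1$, and consider the chains
\[
 W_1=\eta GG',\qquad W_2=\eta E^2,\qquad W_3=\eta E\Gamma E .
\]
The matrix $\Gamma$ anticommutes with $E$ and has norm at most one, so $-W_2\le W_3\le W_2$. From $\Delta=\eta^2\Tr E^2$, $\partial_\eta G=-GJG$ and \eqref{ward} we get
\begin{equation}\label{deriv}
 \eta\partial_\eta\Delta=2\Delta-2\eta^3\Tr J(GE^2+E^2G')=-2\eta^2\Tr JE^2\Gamma=2\eta\Tr JW_3 .
\end{equation}
This proves the first assertion, and allows us to assume that $u$ is small.

Work on the events of Proposition~\ref{p:local} at $z$ and $z'$, and on the event of Lemma~\ref{l:fluct} for $G,G',W_1,W_2,W_3$. The rest of the proof is deterministic on these events. All five chains have squared Hilbert--Schmidt norm at most $CN/\eta$, also after removal of a vertex. So the error in \eqref{offdiag} is $O(\sqrt\delta)$. By \eqref{rank}, the diagonal entries at the neighbors of $o$ can be coupled to Poisson samples from the empirical laws of the full graph, with error $\delta^c$. Consequently, whenever a recursion for the entries at $o$ holds up to $e$ outside $\E_o$-probability $e$, for every $o$, the empirical laws satisfy that recursion up to $C(e+\delta)^c$ in $\dbl$. We use this three times, writing $W^{(1)}_x$ and $W^{(2)}_x$ for the diagonal entries of $W$ in the two blocks.

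\proofstep{1. One resolvent}
Apply Lemma~\ref{l:stab} with $(\alpha,\beta)=(a,b')$. Since $\av a=\av b$ and $\av{a'}=\av{b'}$, its constant is $1+O(\delta^c)$. Hence
\begin{equation}\label{same}
 \av{|a-a'|+|b-b'|}\le C\delta^c .
\end{equation}
By \eqref{schur}, it follows that $\|g-g'\|\le\delta^c$ outside $\E_o$-probability $C\delta^c$.

\proofstep{2. Two resolvents}
By \eqref{update}, $e_o^*W_1e_o=g(\eta+H^*W_1^\circ H)g'$. Thus $(W_1^{(1)},W_1^{(2)})$ obeys the linear recursion \eqref{linear} up to $\delta^c$, as does $(a,b)$. Apply Lemma~\ref{l:stab} to
\[
 (a,\ a,\ 2a+\Re W_1^{(1)}),\qquad(b,\ b,\ 2b+\Re W_1^{(2)}),
\]
and likewise to the imaginary parts. Here the third coordinates are clipped to $[0,4a]$ and $[0,4b]$. Clipping costs $O(\delta^c)$ in mean, by \eqref{same}, $|W_1^{(1)}|\le\sqrt{aa'}$ and $|W_1^{(2)}|\le\sqrt{bb'}$. We obtain $\xi\in\C$ with
\[
 \av{|W_1^{(1)}-\xi a|+|W_1^{(2)}-\xi b|}\le C\delta^c .
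\]
The trace of $W_1$ is real, so $\Im\xi=O(\delta^c)$. Next, $W_2=\eta G^2+\eta G'^2-W_1-W_1^*$. Its diagonal entries therefore equal $2(1-\Re\xi)a$ and $2(1-\Re\xi)b$, up to mean error $C\delta^c$. As $\Tr W_2=Nu$, we conclude that
\begin{equation}\label{xi}
 |1-\xi|\le C(u+\delta^c),\qquad|\Tr JW_2|\le CN\delta^c .
\end{equation}

\proofstep{3. Three resolvents}
Formula \eqref{update} gives
\[
 \sqrt\eta\,Ee_o=(U-U')g+U'(g-g'),\qquad U-U'=-\sqrt\eta\,E^\circ H .
\]
Off the two coordinates at $o$ we also have $\Gamma=\Gamma^\circ+UgU^*+U'g'U'^*$. Up to terms containing $g-g'$, it follows that
\[
 e_o^*(W_2+W_3)e_o=gH^*(W_2^\circ+W_3^\circ)Hg+g(U-U')^*(UgU^*+U'g'U'^*)(U-U')g .
\]
The last term is quadratic in the two matrices
\[
 U^*(U-U')=H^*(\eta G^{2}-W_1)^\circ H,\qquad U'^*(U-U')=H^*(W_1^*-\eta G'^2)^\circ H .
\]
By Step~2, both have $\E_o$-mean norm $O(u+\delta^c)$.

Put $\bar u=u+\delta^{c'}$, with $c'$ much smaller than the preceding exponents. The last term is then at most $\bar u^{3/2}$ outside $\E_o$-probability $C\bar u^c$. Hence the diagonal entries $(\alpha,\beta)$ of the positive matrix $(W_2+W_3)/\bar u$ obey \eqref{linear} up to $C\bar u^c$. By Step~2, clipping them to $[0,Ca]$ and $[0,Cb]$ costs $C\bar u^c$ in mean. Lemma~\ref{l:stab} and $\av a=\av b$ give $|\av\alpha-\av\beta|\le C\bar u^c$. Together with \eqref{xi}, this shows that $|\Tr JW_3|\le CN\bar u^{1+c}$. Now use \eqref{deriv}.
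\end{proof}

\subsection{The overlap estimate}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
Write $z=e^{s/2+\ri\theta}$ and let an overline denote the average over $\theta$. Integrals below are over $s$ in a compact interval $I\subset(\log d_*,\log d)$. Put
\[
 \mathsf e=\frac{\|\partial_\theta\Pi\|_2}{\sqrt{2N}},\qquad\ell=\Big(\frac\Delta{2N\varepsilon^2}\Big)^{1/2}.
\]
We have $\mathsf e^2=r\|\partial_z\Pi\|_2^2/N$, and so $\overline{\ell^2}\le\overline{\mathsf e^2}=\bar f_\eta''(s)/N$. Since $\bar f_\eta'$ increases from $0$ to $N$,
\begin{equation}\label{area}
 \int\overline{\ell^2}\le\int\overline{\mathsf e^2}\le1 .
\end{equation}

\proofstep{1. Propagating the lower bound}
Fix a small $\gamma>0$. At height $\eta$, let $\varepsilon$ be the largest power of $2$ with $\varepsilon^2\le\eta\delta^\gamma$. It is a nondecreasing function of $\eta$. With this choice $u\asymp\delta^\gamma\ell^2$. If $\gamma$ is small enough, then on the event of Proposition~\ref{p:slow},
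\[
 |\eta\partial_\eta\ell|\le\min\big\{\ell,\ C\delta^{c}(\ell^{-1}+\ell^2)\big\}\le C\delta^{c/2}(1+\ell^2).
\]
Off that event we use $|\eta\partial_\eta\ell|\le\ell$. By \eqref{area} and Cauchy--Schwarz, $\int\E\overline{|\eta\partial_\eta\ell|}\le C\delta^c$. When $\varepsilon$ is halved, $\bar\ell$ does not decrease, by the triangle inequality.

Integrate from a small fixed $\eta_0$ down to $\eta$. The total loss is at most $C\eta_0^c+C(N\eta)^{-c}$. Proposition~\ref{p:energy} supplies the initial value, so
\begin{equation}\label{lower}
 \lim_{\eta_0\downarrow0}\ \limsup_{N\to\infty}\int\Big(\sqrt{\Phi_{\eta_0}''}-\E\bar\ell\Big)_+=0 .
\end{equation}

\proofstep{2. The matching upper bound}
Let $\Psi$ be a subsequential limit of the convex functions $\E\bar f_\eta/N$. Jensen's formula and monotonicity in $\eta$ give $s\le\Psi\le\Phi$. By \eqref{lower}, $\Psi''\ge\Phi''$ as measures on $(\log d_*,\log d)$. By Proposition~\ref{p:fixed}(iii), $\Phi''$ has no mass on $[\log d,\infty)$. Thus $\Psi-\Phi$ is convex and nonpositive on $(\log d_*,\infty)$, and vanishes for $s\ge\log d$. It must vanish on the whole half-line. Consequently,
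\begin{equation}\label{upper}
 \int\E\overline{\mathsf e^2}\longrightarrow\int\Phi''=\lim_{\eta_0\downarrow0}\int\Phi_{\eta_0}''.
\end{equation}

\proofstep{3. The case of equality}
Expand the square in $\int\E\overline{(\ell-\sqrt{\Phi''_{\eta_0}})^2}$. By \eqref{lower} and \eqref{upper}, this quantity tends to zero as $N\to\infty$ and then $\eta_0\downarrow0$. So $\sqrt{\Phi''_{\eta_0}}$ is Cauchy in $L^2(I)$, and its limit is $\sqrt{\Phi''}$. Therefore $\ell\to\sqrt{\Phi''}$ in mean square, and $\int\E(\overline{\mathsf e^2}-\overline{\ell^2})\to0$.

The matrix $D(z)=(\Pi(ze^{\ri\varepsilon})-\Pi(z))/\varepsilon$ is the mean of $\partial_\theta\Pi(ze^{\ri t})$ over $0\le t\le\varepsilon$. Hence
\[
 \frac1{2N\varepsilon}\int_0^\varepsilon\overline{\|\partial_\theta\Pi(ze^{\ri t})-D(z)\|_2^2}\dd t=\overline{\mathsf e^2}-\overline{\ell^2}.
\]
It follows that $\mathsf e\to\sqrt{\Phi''}$ in mean square. Since $\Phi''=\pi r\rho_d$, this is the Hilbert--Schmidt estimate. Finally, $\|D\|^2\le\varepsilon^{-2}=o(N)$ and $\|\partial_\theta\Pi\|=|z|\,\|\partial_z\Pi\|$. The same identity therefore gives the operator norm estimate.
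\end{proof}

\section{Gaussian marks and point-process convergence}\label{s:marks}

From now on $z$ is random and independent of the graph. It is uniform on a measurable set $B_N$ contained in a fixed compact subset of $\mathbb A_d$, and the area of $B_N$ is bounded below. Put
\[
 z_w=z+w/\sqrt N,\qquad T(w)=A-z_w,\qquad\mu_N=\sum_j\delta_{\sqrt N(\lambda_j-z)} .
\]
We fix a radius $R$ and an integer $K$, and set $\eta=K/N$. The limit $N\to\infty$ is taken first, then the hub degree tends to infinity, and finally $K\to\infty$. For random quantities, $o(1)$ and $O(1)$ are meant in probability in this order.

\subsection{The planting identity}
A \emph{gadget} is a directed forest on $m$ new vertices, together with finitely many dangling in-edges and out-edges. To plant it, attach each dangling edge to an independent uniform old vertex. Let $A^+$ be the resulting adjacency matrix.

\begin{lemma}[Invariance under planting]\label{l:plant}
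Fix a gadget. After a uniform relabelling of the vertices, the laws of $A^+$ and $A\oplus0_m$ are at total variation distance $o(1)$.
\end{lemma}

\begin{proof}
Condition on the event, of probability $1-O(1/N)$, that the attachment vertices are distinct. Compare with the directed Erd\H{o}s--R\'enyi law on $N+m$ vertices with edge probability $d/N$. The density of the relabelled $A^+$ is proportional to the number of ordered $m$-tuples of vertices whose incident edges form exactly the gadget. If the forest has $k$ components, this number divided by $N^k$ is bounded. By local weak convergence it tends in probability to a positive constant. So the density tends to one in $L^1$. The same argument applies to the gadget consisting of $m$ isolated vertices.
\end{proof}

For almost every $z$ there are finitely supported weights $\varpi_\ell\ge0$, $\ell\ge0$, with
\begin{equation}\label{weights}
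 \sum_\ell\varpi_\ell z^{-\ell}=\sum_\ell\varpi_\ell z^{-2\ell}=0,\qquad\sum_\ell\varpi_\ell|z|^{-2\ell}=1 .
\end{equation}
Otherwise, separation of convex sets would give $(c_1,c_2)\ne0$ with $\Re(c_1z^{-\ell}+c_2z^{-2\ell})\ge0$ for all $\ell$. If $|z|\ne1$ and $\arg z/\pi$ is irrational, the dominant term oscillates, and this is impossible. We choose the weights measurably in $z$.

A \emph{hub} with parameter $D$ is a new vertex with the following paths attached. For each $\ell$, there are Poisson$(D\varpi_\ell)$ many directed paths from the hub to the old graph, each with $\ell$ new interior vertices. There is an independent family of the same kind directed toward the hub. We plant $K$ independent hubs. Lemma~\ref{l:plant} applies after conditioning on the numbers of paths.

Eliminating the interior vertices from $A^+-z_w$ leaves the Schur complement
\begin{equation}\label{border}
 \Lambda\begin{pmatrix}T(w)/\eta&X(w)\\Y(w)^*&-z_wK/D\end{pmatrix}\Lambda,\qquad
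 \Lambda=\diag\big(\sqrt\eta\,I_N,\sqrt{D/K}\,I_K\big).
\end{equation}
The column of $X(w)$ belonging to a hub is $\sqrt{N/D}\sum z_w^{-\ell}e_x$. The sum runs over its incoming paths, and $x$ is the old endpoint of the path. The rows of $Y(w)^*$ are formed in the same way from the outgoing paths. By Poisson splitting and \eqref{weights}, the entries of $X(0)$ and $Y(0)$ are independent, with
\begin{equation}\label{iso}
 \E X_{xk}=\E X_{xk}^2=0,\qquad\E|X_{xk}|^2=1,
\end{equation}
and likewise for $Y$. For a unit vector $v$, the \emph{mark} $v^*X(0)$ is compound Poisson. It satisfies Lindeberg's condition as $D\to\infty$ whenever the empirical laws of $N|v(x)|^2$ are uniformly integrable. Also $\E|v^*(X(w)-X(0))|^2=O(1/N)$ for fixed $z,D,K$.

\subsection{The Gaussian marked determinant}
Call a holomorphic matrix function on $|w|\le R$ \emph{nearly linear} if it has the form $\sum_{j\ge1}w^jQ_j$ with
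\[
 \|Q_1\|_2=O(1),\qquad\|Q_1\|=o(1),\qquad\sum_{j\ge2}R^j\|Q_j\|_2=o(1).
\]
This class is preserved by sums, by products, by multiplication with bounded constant matrices, and by $Q\mapsto(1+Q)^{-1}-1$.

\begin{lemma}[The microscopic chart]\label{l:chart}
With probability $1-o(1)$, the space $\cL(z_w)$ is, for $|w|\le R$, the graph of a nearly linear map $Q(w):\cL(z)\to\cL(z)^\perp$.
\end{lemma}

\begin{proof}
Let $p(w)=\|\partial_w\Pi(z_w)\|$. By Theorem~\ref{t:flat} and continuity of translations in $L^1$,
\begin{equation}\label{disk}
 \int_{|w|\le3R}\Big(p^2+\big|\|\partial_w\Pi\|_2^2-\pi\rho_d(z)\big|\Big)\dd^2w=o(1).
\end{equation}
Let $w_0$ maximize $(3R-|w|)p(w)$, and suppose that the maximum is at least a fixed $\gamma\le1/8$. On the disk of radius $\gamma/(2p(w_0))$ about $w_0$ we have $p\le2p(w_0)$, so $\Pi$ moves by at most $2\gamma$ in norm. There the spaces are graphs of a holomorphic matrix $\tilde Q$ over $\cL(z_{w_0})$, and $\|\tilde Q'\|\asymp p$ by \eqref{chart}. The mean value inequality for the subharmonic function $\|\tilde Q'\|^2$ gives $\int p^2\ge c\gamma^2$, contrary to \eqref{disk}.

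Hence $p=o(1)$ uniformly on $|w|\le2R$, and $Q$ is defined there with $\|Q\|+\|Q'\|=o(1)$. The mean of $\|Q'\|_2^2$ over the disk of radius $t$ is $\sum_jjt^{2j-2}\|Q_j\|_2^2$. By \eqref{chart} and \eqref{disk}, it equals $\pi\rho_d(z)+o(1)$ both for $t=R$ and for $t=2R$. Subtract the two relations and apply Cauchy--Schwarz.
\end{proof}

Gaussian matrices below have independent standard complex entries. For $\varrho\ge0$, let $\Theta/\varrho$ be the Ginibre process rescaled to intensity $\varrho^2/\pi$. It is empty when $\varrho=0$.

\begin{lemma}[A Gaussian pencil]\label{l:pencil}
Let $Q(w)$ be deterministic and nearly linear, with $K$ rows, and suppose that $\|Q_1\|_2\to\varrho$ as $K\to\infty$. Let $X_1,X_2$ be independent Gaussian matrices with $K$ columns, with $X_1$ square. Then the zeros of $\det(X_1+Q(w)X_2)$ in $|w|<R$ converge in law to $\Theta/\varrho$.
\end{lemma}

\begin{proof}
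Write $X_1=K^{-1/2}U\diag(x_1,\ldots,x_K)V^*$, where the $x_i$ increase and $U,V$ are Haar unitaries independent of each other and of $(x_i)$. With $B(w)=\sqrt K\,U^*Q(w)X_2V$,
\begin{equation}\label{minors}
 \frac{\det(X_1+Q(w)X_2)}{\det X_1}=\sum_{S\subset\{1,\ldots,K\}}\frac{\det B_{SS}(w)}{\prod_{i\in S}x_i}.
\end{equation}
The minors are orthogonal in $L^2$, since the law of $B$ is unchanged when a column is multiplied by a phase. Given $U$, the columns are independent with covariance $KU^*QQ^*U$. If $|S|=m$ and $e_m$ is the elementary symmetric function of the eigenvalues, then
\[
 \E|\det B_{SS}|^2=m!\,K^m\binom Km^{-1}e_m(QQ^*)\le\big(m\|Q\|_2^2\big)^m .
\]
Deleting $j$ rows of $X_1$, interlacing and the mean of an inverse Wishart matrix give $\E\sum_{i>j}x_i^{-2}\le1/j$. Hence $\E x_i^{-2}\le Ci^{-2}$ for $i\ge2$. Also $x_1^2$ is a standard exponential variable~\cite{Ed}. So $\sum_ii^{1/2}x_i^{-2}$ is tight, and by monotonicity so is $\sup_ii^{3/2}x_i^{-2}$. Finally,
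\[
 \sum_{|S|=m}\prod_{i\in S}i^{-3/2}\le t^{-m}\prod_i(1+ti^{-3/2})\le C^mm^{-3m/2}\qquad(t=m^{3/2}).
\]
These bounds allow us to truncate \eqref{minors} to $S\subset\{1,\ldots,k\}$. The error is small in probability, locally uniformly in $w$ and uniformly in $K$.

Since $\|Q_1Q_1^*\|_2\to0$, each fixed corner of $KU^*Q_1Q_1^*U$ tends to $\varrho^2I$ in probability. Each fixed corner of $B(w)$ therefore converges to $\varrho w$ times a Gaussian matrix independent of $(x_i)$.

The function $\det(X_1+\varrho w)/\det X_1$ has the same expansion with $B=\varrho w\sqrt K\,U^*V$. Its minors are orthogonal and obey the same bound, and its corners have the same limit. The two random analytic functions thus have the same subsequential limits, which equal one at the origin. The eigenvalues of $-X_1$ converge locally to $\Theta$~\cite{Gi}. Hurwitz's theorem completes the proof.
\end{proof}

We record the counting estimates that follow from Proposition~\ref{p:local}. Let $\mathcal N(t)$ be the number of singular values of $T$ in $[0,t/N]$, and put $\mathcal Z(t)=\sum_it^2/(N^2\sigma_i^2+t^2)$. Then $\mathcal Z(t)\asymp t$ with probability tending to one as $N\to\infty$ and then $t\to\infty$. We have $\mathcal N(t)\le2\mathcal Z(t)$ and $\mathcal Z(t)\le\mathcal N(Lt)+2L^{-2}\mathcal Z(Lt)$. In the same sense, therefore,
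\begin{equation}\label{count}
 ct\le\mathcal N(t)\le Ct,\qquad\sum_{N\sigma_i>t}(N\sigma_i)^{-2}\le C/t .
\end{equation}

Let $U_0,V_0$ be the matrices of left and right singular vectors of $T$ with $\sigma_i\le\eta$. The map $(y_1,y_2)\mapsto y_2+U_0V_0^*y_1$ is bounded, and is bounded below by $1/\sqrt2$ on $\cL(z)$. By Lemma~\ref{l:chart} it is bounded below on $\cL(z_w)$. Hence
\[
 \cR(w)=\big(T(w)/\eta+U_0V_0^*\big)^{-1}
\]
is holomorphic and bounded on $|w|\le R$. Then $\cR T(w)/\eta$ and $T(w)\cR/\eta$ are bounded too, which gives
\begin{equation}\label{dom}
 \cR\cR^*\le C\eta\,\fa(z_w),\qquad\cR^*\cR\le C\eta\,\fb(z_w).
\end{equation}
As $\eta\fa$ is the first diagonal block of $\Pi$, Lemma~\ref{l:chart} also gives $\sup_w\|\cR\|_2^2\le CK$. For $N\times K$ matrices $X,Y$ and $\omega\in\C$, two applications of the Schur complement formula yield
\begin{equation}\label{M}
 \det\begin{pmatrix}T(w)/\eta&X\\Y^*&-\omega\end{pmatrix}=\frac{\det\cM(w)}{\det\cR(w)},\qquad
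 \cM=\begin{pmatrix}I&0\\0&-\omega\end{pmatrix}-(V_0,Y)^*\,\cR\,(U_0,X).
\end{equation}
The matrix $\cM$ has size $O(K)$.

\begin{lemma}[Gaussian marks give a Ginibre process]\label{l:gauss}
Let $X,Y$ be independent Gaussian matrices and $\omega=0$. There is $\varrho=O(1)$, determined by $(z,A,Y)$, such that the conditional law of the zeros of $\det\cM$ in $|w|<R$ is within $o(1)$ of that of $\Theta/\varrho$. On an event of probability $1-o(1)$, the variable $1/\det\cM(0)$ is tight as $N\to\infty$.
\end{lemma}

\begin{proof}
By unitary invariance of $X$ and $Y$, we may work in the singular bases of $T$. Let $\mathsf c$ and $\mathsf s$ be the diagonal matrices with entries $\eta/\sqrt{\sigma_i^2+\eta^2}$ and $\sigma_i/\sqrt{\sigma_i^2+\eta^2}$. Then
\[
 \cL(z_w)=\{((\mathsf c-\mathsf sQ)\phi,(\mathsf s+\mathsf cQ)\phi):\phi\in\C^N\}.
\]
The matrix $\mathsf c-\mathsf sQ$ is invertible because $\cL(z_w)$ is a graph over the first block. Multiplying by it, we see that the zeros in question are those of $\det\big(\cT(w),\binom X0\big)$, where
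\[
 \cT(w)=\begin{pmatrix}\mathsf s+\mathsf cQ(w)\\K^{-1/2}Y^*(\mathsf c-\mathsf sQ(w))\end{pmatrix}.
\]
The Gaussian bounds $\E\|Y^*B\|\le C(\sqrt K\|B\|+\|B\|_2)$ and $\E\|Y^*B\|_2^2=K\|B\|_2^2$ show that $\|\cT(0)\|\le C$ and that $\cT(w)-\cT(0)$ is nearly linear.

\proofstep{1. Nondegeneracy}
A Gaussian matrix of size $2k\times k$ has least singular value at least $c\sqrt k$ with probability tending to one. By \eqref{count}, at most $K/2$ entries of $\mathsf s$ are below a small constant. The second block of $\cT(0)$ is bounded below on these coordinates, and the first block is bounded below on the others. Hence $\cT(0)^*\cT(0)\ge c$.

Also by \eqref{count}, at least $2K$ entries of $\mathsf c$ are bounded below. So every $(\phi_1,\phi_2)\in\ker\cT(0)^*$ satisfies $|\phi_1|\ge K^{-1/2}|\mathsf cY\phi_2|\ge c|\phi_2|$. We can therefore choose a bounded $K\times(N+K)$ matrix $P$ with $P\cT(0)=0$, whose first $N$ columns form a matrix $\Xi_0$ with orthonormal rows.

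\proofstep{2. Reduction to a pencil}
Let $\cT^+$ be the bounded left inverse of $\cT(0)$ and put $B(w)=(\cT(w)-\cT(0))\cT^+$. Then $\cT(w)=(1+B)\cT(0)$. Let $\Xi(w)$ consist of the first $N$ columns of $P(1+B)^{-1}$. Up to a nonvanishing factor, our determinant is $\det(\Xi(w)X)$. The function
\[
 \hat Q(w)=(\Xi(w)\Xi_0^*)^{-1}\Xi(w)-\Xi_0
\]
is nearly linear, and $\hat Q\Xi_0^*=0$. So $X_1=\Xi_0X$ is a square Gaussian matrix independent of $\hat QX$. Lemma~\ref{l:pencil} applies to $\det(X_1+\hat QX)$, with $\varrho=\|\hat Q_1\|_2$.

\proofstep{3. The value at zero}
The same operations give
\[
 |\det\cM(0)|^2=K^K\,\frac{\det(\cT(0)^*\cT(0))}{\det(\mathsf s+\mathbf1_{\sigma\le\eta}\mathsf c)^2}\,\frac{|\det X_1|^2}{\det PP^*}.
\]
The matrices $\cT(0)^*\cT(0)$ and $(\mathsf s+\mathbf1_{\sigma\le\eta}\mathsf c)^2$ are bounded above and below, and differ by rank $O(K)$. Thus $|\det\cM(0)|\ge c_K|\det X_1|$.
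\end{proof}

\subsection{Identification of the point-process limit}

\begin{proposition}[Subsequential limits]\label{p:mixture}
The pairs $(\rho_d(z),\mu_N)$ are tight. Every limit has the form $(\rho,\Theta/\varrho)$, where $0\le\varrho<\infty$ and $\Theta$ is independent of $(\rho,\varrho)$. Moreover, $1/(N\sigma_{\min}(A-z))$ is tight.
\end{proposition}

\begin{proof}
Let $\cM_D$ be the matrix \eqref{M} formed from the hub vectors in \eqref{border}, with $\omega=z_wK/D$. The zeros of its determinant are the rescaled eigenvalues of $A^+$ in $|w|<R$. We claim that, as $N\to\infty$ and then $D\to\infty$, its conditional law given $(z,A)$ approaches that of the Gaussian matrix $\cM$ in Lemma~\ref{l:gauss}.

By \eqref{iso}, $\E\|Y^*BX\|_2^2=K^2\|B\|_2^2$ and $\E\|BX\|_2^2=K\|B\|_2^2$, both for the hub vectors at $w=0$ and for Gaussian vectors. Since $\|\cR\|_2$ is bounded, the dependence of $X,Y$ on $w$ is negligible, and both families of holomorphic functions are tight. It suffices to compare them at finitely many points $w$.

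Each $z_w$ has a bounded density, so \eqref{count} and Lemma~\ref{l:ui} apply to it. By \eqref{dom} and \eqref{count}, the singular values of $\cR(w)$ below a threshold $\gamma$ contribute arbitrarily little to its Hilbert--Schmidt norm when $\gamma$ is small. Discard them. Boundedly many singular vectors remain, and by \eqref{dom} each of them satisfies
\[
 N|v(x)|^2\le CK\gamma^{-2}\big(a_x(z_w)+b_x(z_w)\big).
\]
The columns of $U_0$ and $V_0$ satisfy the same bound at $w=0$. By Lemma~\ref{l:ui}, the marks of all these vectors satisfy Lindeberg's condition. By \eqref{iso}, they are asymptotically jointly Gaussian with the required covariances. This proves the claim.

By Lemma~\ref{l:gauss}, the limiting determinant is nonzero at the origin outside probability $o(1)$. Hurwitz's theorem transfers the conclusion of that lemma to the eigenvalues of $A^+$. Lemma~\ref{l:plant} transfers it to $A$. Letting $K\to\infty$ and then $R\to\infty$ proves the first two assertions.

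For the last, note that outside probability $o(1)$ the norms of $\cM_D(0)^{-1}$, $\cR X$ and $Y^*\cR$ are tight. By the block inversion formula, so is the norm of the inverse of the middle matrix in \eqref{border}. The elimination of the interior vertices uses bounded triangular matrices. Hence $N^{-1}\|(A^+-z)^{-1}\|$ is tight on this event. Apply Lemma~\ref{l:plant} once more.
\end{proof}

\begin{proof}[Proof of the main theorem]
We show that $\varrho^2=\pi\rho$ in Proposition~\ref{p:mixture}. Fix $K$ and consider
\[
 \phi_N(w)=f_\eta(z_w)-\log|\det T(w)|^2=\sum_i\log\Big(1+\frac{\eta^2}{\sigma_i(z_w)^2}\Big)\ge0 .
\]
Its distributional Laplacian, divided by $4\pi$, is $\pi^{-1}\|\partial_w\Pi\|_2^2\dd^2w-\mu_N$. By \eqref{count} and the last assertion of Proposition~\ref{p:mixture}, the variables $\phi_N(w)$ are tight, uniformly for $|w|\le N^{1/4}$. Here we use that the proposition holds for every admissible sequence of sets $B_N$, and in particular for translates.

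Let $R_N\to\infty$ sufficiently slowly along the chosen subsequence, and put $\tilde\phi_N(w)=R_N^{-2}\phi_N(R_Nw)$ on the unit disk. In probability, this function tends to zero in measure. Let $p_N$ be the logarithmic potential whose Laplacian is the positive part of that of $\tilde\phi_N$ on the disk. This measure has tight total mass by Theorem~\ref{t:flat}. So $p_N$ is tight in $L^1$, and its supremum on the disk is bounded above in probability.

The function $p_N-\tilde\phi_N\le p_N$ is subharmonic. A sequence of subharmonic functions that is bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$~\cite[Theorem~4.1.9]{Ho}. It follows that $\tilde\phi_N\to0$ in $L^1_{\rm loc}$, in probability. For a smooth $\psi$ supported in the unit disk with integral one, we obtain
\[
 R_N^{-2}\int\psi(w/R_N)\dd\mu_N-\frac1{\pi R_N^2}\int\psi(w/R_N)\,\|\partial_w\Pi\|_2^2\dd^2w\longrightarrow0 .
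\]
The first term converges to $\varrho^2/\pi$, jointly with $\rho_d(z)$, by the law of large numbers for $\Theta$. By Theorem~\ref{t:flat}, the second differs from $\rho_d(z)$ by an error whose limiting mean tends to zero as $K\to\infty$. Hence $\varrho^2=\pi\rho$.

We have shown that the process rescaled by $\sqrt{\pi\rho_d(z)N}$ converges to $\Theta$ when $z$ is uniform on $B_N$. Suppose that the theorem fails. Then, along a subsequence, the difference of the two Laplace functionals has a constant sign and modulus at least $c$ on a set $B_N$ of area at least $c$, inside a compact subset of $\mathbb A_d$. Averaging over $B_N$ gives a contradiction.
\end{proof}

\appendix
\section{Statistics at a typical eigenvalue}\label{s:app}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
We may assume that $\psi\ge0$. Fix a nonnegative $f\in C_c(\C)$ with integral one. For any weights $t_j\in[0,1]$ not depending on $z$, uniform continuity gives
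\begin{equation}\label{campbell}
 \frac1N\sum_jt_j\psi(\lambda_j)=\int\psi(z)\sum_jt_jf\big(\sqrt N(\lambda_j-z)\big)\dd^2z+o(1).
\end{equation}
Take $t_j=1$. The convergence proved in Section~\ref{s:marks} and Fatou's lemma show that every limit of the mean eigenvalue measure dominates $\rho_d(z)\dd^2z$ on $\mathbb A_d$.

Let $\Psi(s)$ be a subsequential limit of the angular averages of $N^{-1}\E\log|\det(A-z)|^2$. By Jensen's formula, $\Psi''$ is the limiting distribution of $\log|\lambda_j|^2$ on the real line. Thus $s\le\Psi\le\Phi$, and $\Psi''\ge\Phi''$ on $(\log d_*,\log d)$. Step~2 in the proof of Theorem~\ref{t:flat} gives $\Psi=\Phi$ on $(\log d_*,\infty)$. The two measures therefore assign the same mass to every subannulus, and the domination is an equality. This is the first assertion.

Now draw $z$ with density proportional to $\psi$. The nonnegative variables $\int f\dd\mu_N$ converge in law, and their means converge to the mean of the limit. Hence they are uniformly integrable. Let $t_j$ be the indicator in the theorem. The sum on the right of \eqref{campbell} is at most $\int f\dd\mu_N$, and is a function of $\mu_N$ that is almost surely continuous under the limiting law. So its expectation converges.

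By Campbell's formula, the limit at $z$ is $\rho_d(z)$ times the probability that the reduced Palm process of $\Theta$ has no point in the disk of radius $\sqrt{\pi\rho_d(z)}\,t$. This Palm process is determinantal, and its kernel projects onto the span of $w^ke^{-|w|^2/2}$, $k\ge1$. Its squared moduli are distributed as independent Gamma$(k+1)$ variables~\cite[Section~4.7]{HKPV}. This gives the stated product.
\end{proof}

\end{document}
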